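\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\conc}{d_{\mathrm{conc}}}
\newcommand{\haus}{d_{\mathrm{H}}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\OD}{ObsDiam}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\title[Partially divergent Ricci curvature]{Concentration limits of weighted manifolds\\ with partially divergent Ricci curvature}
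\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider weighted Riemannian manifolds of arbitrary dimensions with bounded observable diameter and nonnegative $N$-Ricci curvature for a fixed $N<0$.
We prove that, if all but $k$ eigenvalues of the curvature diverge in measure, then a subsequence concentrates to a rectifiable metric measure space of dimension at most $k$.
This extends the Gromov--Milman theorem from one-point limits to limits of any finite dimension, and it accounts for the one-dimensional limit of Cauchy spaces by curvature alone.
As an application, we obtain precompactness and rectifiability theorems for negative $N$ in bounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

Positive Ricci curvature is the basic geometric source of concentration of measure.
Gromov and Milman \cite{GM} showed that closed Riemannian manifolds whose Ricci curvature diverges to infinity form a L\'evy family: their $1$-Lipschitz functions are asymptotically constant.
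In terms of Gromov's observable distance \cite{Grmv,MMG}, such manifolds concentrate to a point.

Much less is known about concentration to other spaces.
Lower curvature bounds pass to the limit \cite{FS,KOS,Oshima}, but these results assume that a limit exists.
Existence has been established for particular families, such as products and ellipsoids \cite{Grmv,KS}, by using their explicit structure.

Esaki, Kazukawa, and Mitsuishi \cite[Theorem 1.4]{EKM} found that the $n$-dimensional Cauchy space with exponent $\beta$, scaled by $1/\sqrt n$, concentrates to a half line.
Their proof uses the fact that this space is a cone over a sphere.
They also computed that its $(-\beta)$-weighted Ricci curvature is nonnegative and diverges in all directions except the radial one, and they offered this as an interpretation of why one direction survives.
In this paper, we turn that interpretation into a general theorem.
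Our setting is as follows.

\begin{dfn}\label{dfn:adm}
A {\it weighted manifold} is a complete connected Riemannian manifold $(M,g)$ of positive dimension, without boundary, with a probability measure $\mu=e^{-V}\vol_g$, where $V$ is smooth.
For $\beta>0$, let $r_1\le r_2\le\cdots$ be the eigenvalues of
\[
\Ric_{-\beta}:=\Ric_g+\nabla^2V+\frac{dV\otimes dV}{\dim M+\beta},
\]
and put $r_i:=\infty$ for $i>\dim M$.
For an integer $k\ge0$, a sequence $\{(M_n,\mu_n)\}_{n=1}^\infty$ of weighted manifolds is {\it $(\beta,k)$-admissible} if
\begin{enumerate}
\item[(A1)] $\Ric_{-\beta}\ge0$ on every $M_n$,
\item[(A2)] $\sup_n\OD(M_n;-\kappa)<\infty$ for every $\kappa>0$,
\item[(A3)] $\mu_n(\{r_{k+1}\le R\})\to0$ as $n\to\infty$ for every $R>0$.
\end{enumerate}
\end{dfn}

Condition (A2) holds for every concentrating sequence.
If (A1) and (A3) hold for the Bakry--\'Emery tensor $\Ric_g+\nabla^2V$, in particular for the Ricci tensor of unweighted closed manifolds, then they hold for every $\beta$.
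Nothing is assumed about the dimensions, the size of $V$, or the way in which the eigenspaces vary.

Our main results are the next two theorems.

\begin{thm}\label{thm:cpt}
Every $(\beta,k)$-admissible sequence has a subsequence that concentrates to a metric measure space.
\end{thm}

\begin{thm}\label{thm:rect}
If a $(\beta,k)$-admissible sequence concentrates to $(Y,d_Y,m)$, then $Y$ is rectifiable of dimension at most $k$.
That is, there are countably many compact sets $A_i$ covering $m$-almost all of $Y$ and bi-Lipschitz embeddings
\[
F_i\colon A_i\to\R^{l_i},\qquad 0\le l_i\le k,
\]
such that $(F_i)_\#(m|_{A_i})$ is absolutely continuous with respect to the Lebesgue measure.
\end{thm}

The Cauchy spaces are $(\beta,1)$-admissible.
The bound $k$ is attained, and Theorem \ref{thm:cpt} fails if $0$ in (A1) is replaced by a negative number; see Section \ref{sec:ex}.
The limit satisfies $\CD(0,-\beta)$ by \cite{Oshima}.
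We do not prove that the integers $l_i$ are all equal.

In bounded dimension, (A3) is automatic and the convergence improves.

\begin{cor}\label{cor:box}
Every sequence of weighted manifolds of dimension at most $k$ satisfying {\rm (A1)} and {\rm (A2)} has a box-convergent subsequence, and the limit is rectifiable of dimension at most $k$.
\end{cor}

This is a counterpart, for negative effective dimension $N=-\beta$, of Gromov's precompactness theorem and of the rectifiability theorems of Cheeger--Colding \cite{CC} and Mondino--Naber \cite{MN}.
Those theorems rest on the Bishop--Gromov inequality, which is unavailable here.
Convergence under $\CD(K,N)$ with $N<0$ was studied in \cite{MRS,Oshima}, where the subject is the stability of the condition.

The analytic input is the following dimension-free estimate.
Gradient estimates for $N<0$ are among the problems listed by Ohta \cite[Section 1]{Ohta}.
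Ours concerns the Poisson semigroup $P_y:=e^{-y\sqrt{-L}}$ of $L:=\Delta-\langle\nabla V,\nabla\,\cdot\,\rangle$.

\begin{thm}\label{thm:grad}
Let $M$ be a weighted manifold with $\Ric_{-\beta}\ge0$, and put
\[
b:=1+\frac2\beta,\qquad p:=2-\frac1{4b}.
\]
For every bounded Borel function $f$ and every $y>0$, we have
\[
\bigl(|\nabla P_yf|^2+|\partial_yP_yf|^2\bigr)^{1/2}\le\frac{4b}{y}\,(P_y|f|^p)^{1/p}.
\]
\end{thm}

By duality, this bounds the Fisher information of the Poisson kernel in each direction.
The directions of divergent curvature carry asymptotically no information about a finite partition of $M_n$.
Hence only a bounded amount of information appears at each dyadic scale, which gives Theorem \ref{thm:cpt}.
Because $p<2$, these amounts have a bounded moment of order greater than one.
It follows that, at almost every point of $Y$, the doubling constant at radius $r$ is $r^{-o(1)}$.
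This weak substitute for Bishop--Gromov suffices, since a Hessian estimate gains a full power of $r$.

Several of our tools have precedents.
The Fisher information of the heat kernel was used by Ge \cite{Ge} to prove Gromov's volume growth conjecture; see also \cite{Ant,Koi,KZ}.
These works show, in a fixed dimension, how positive curvature lowers the dimension at large scales.
Subharmonic powers of a gradient go back to Stein and Weiss, and to Bakry \cite{Bakry} on manifolds.
Bounding displacement by entropy is an idea of Nash \cite{Nash}.
We integrate Hessians along geodesics as in \cite{CC}, and we lift transport plans from a concentration limit as in \cite{FS}.

Section \ref{sec:pre} collects standard material, and Section \ref{sec:grad} contains the proof of Theorem \ref{thm:grad}.
Theorem \ref{thm:cpt} is proved in Section \ref{sec:cpt}.
We estimate the measure of small balls in Section \ref{sec:ball} and prove Theorem \ref{thm:rect} and Corollary \ref{cor:box} in Section \ref{sec:rect}.
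Section \ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Concentration of metric measure spaces}
Our terminology is that of \cite{MMG}.
An {\it mm-space} is a complete separable metric space with a Borel probability measure, which we take to have full support.
Closed balls are written $B_r(x)$.
The observable diameter $\OD(X;-\kappa)$ is the supremum, over $f\in\Lip_1(X)$, of the least length of an interval containing $f$ with probability at least $1-\kappa$.
We write $\haus$ for the Hausdorff distance associated with the Ky Fan metric, which metrizes convergence in measure.
We use the following properties of the box distance $\square$ and the observable distance $\conc\le\square$.

\begin{lem}[{\cite[Chapters 4, 5, and 9]{MMG}}]\label{lem:facts}
\leavevmode
\begin{enumerate}
\item A sequence $\{X_n\}$ has a box-convergent subsequence if, for every $\ep>0$, there is $D$ such that $X_n$, for large $n$, contains a set of at most $D$ points and of diameter at most $D$ whose $\ep$-neighborhood has measure at least $1-\ep$.
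\item If $\Phi\colon X\to Y$ preserves the measures, then
\[
\conc(X,Y)\le\haus(\Lip_1(X),\Phi^*\Lip_1(Y)).
\]
\item If $(X_n,\mu_n)$ concentrates to $(Y,m)$, then there are Borel maps $p_n\colon X_n\to Y$ and $\ep_n\to0$ such that $(p_n)_\#\mu_n\to m$ weakly,
\begin{equation}\label{eq:enforce}
\haus(\Lip_1(X_n),p_n^*\Lip_1(Y))\le\ep_n,
\end{equation}
and, for $x,x'$ in a set of measure at least $1-\ep_n$,
\begin{equation}\label{eq:almostlip}
d_Y(p_nx,p_nx')\le d_{X_n}(x,x')+\ep_n.
\end{equation}
\end{enumerate}
\end{lem}

For weighted manifolds, we may and do assume in (3) that
\begin{equation}\label{eq:exact}
(p_n)_\#\mu_n=m.
\end{equation}
Indeed, first move $p_n$ by at most $1/n$ so that it has countable range.
By Strassen's theorem, its law can be coupled with $m$ so that the distance tends to $0$ in probability.
Since $\mu_n$ has no atoms, each fiber of $p_n$ can be mapped onto the corresponding conditional measure of the coupling.
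The new maps satisfy \eqref{eq:exact}, and their distance to the old ones tends to $0$ in measure.

\subsection{Weighted manifolds}
Let $M$ be a weighted manifold with $\Ric_{-\beta}\ge0$.
The operator $L$ is essentially self-adjoint on $C_c^\infty(M)$, and its diffusion does not explode since $M$ is complete and $\mu$ is finite; see \cite{BGL,Davies}.
The spectral theorem gives
\begin{equation}\label{eq:approx}
\|f-P_yf\|_2\le y\|\nabla f\|_2.
\end{equation}
Let $X_t$ be the stationary diffusion and let $f\in\Lip_1(M)$.
For bounded $f$, Davies' estimate $\|e^{-\lambda f}e^{tL}e^{\lambda f}\|_{2\to2}\le e^{\lambda^2t}$ \cite{Davies}, applied to the constant function, yields
\begin{equation}\label{eq:gauss}
\bP(|f(X_t)-f(X_0)|>s)\le2e^{-s^2/4t}.
\end{equation}
By truncation, this holds for unbounded $f$ as well.

We write $\|\nabla^2u\|$ for the {\it operator} norm of the Hessian and put $\Gamma_2(u):=\frac12L|\nabla u|^2-\langle\nabla u,\nabla Lu\rangle$.
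The next lemma is the Bochner inequality of \cite{KM,Ohta} with a Hessian term retained.

\begin{lem}
For smooth $u$, we have
\begin{equation}\label{eq:bochner}
\Gamma_2(u)+(b-1)(Lu)^2\ge\frac1b\|\nabla^2u\|^2+\Ric_{-\beta}(\nabla u,\nabla u).
\end{equation}
If $u$ also lies in the domain of $L$, then
\begin{equation}\label{eq:hess}
\int_M\Bigl(\frac1b\|\nabla^2u\|^2+\Ric_{-\beta}(\nabla u,\nabla u)\Bigr)d\mu\le b\|Lu\|_2^2.
\end{equation}
\end{lem}

\begin{proof}
Put $a:=\langle\nabla V,\nabla u\rangle/(\dim M+\beta)$.
Since $\Delta u=Lu+(\dim M+\beta)a$, Bochner's formula reads
\[
\Gamma_2(u)=|\nabla^2u-ag|_{\mathrm{HS}}^2+2aLu+\beta a^2+\Ric_{-\beta}(\nabla u,\nabla u).
\]
We have $2aLu\ge-\frac\beta2a^2-(b-1)(Lu)^2$ and
\[
\|\nabla^2u\|^2\le(|\nabla^2u-ag|_{\mathrm{HS}}+|a|)^2\le b\bigl(|\nabla^2u-ag|_{\mathrm{HS}}^2+\tfrac\beta2a^2\bigr).
\]
This proves \eqref{eq:bochner}.
Integration gives \eqref{eq:hess} for $u\in C_c^\infty(M)$, and approximation in the graph norm gives the general case.
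\end{proof}

By \cite[Theorem 4.10]{Ohta}, $M$ satisfies $\CD(0,-\beta)$.
Thus, along the $W_2$-geodesic $\rho_t\mu$ between compactly supported measures with bounded densities,
$\int\rho_t^s\,d\mu\le(1-t)\int\rho_0^s\,d\mu+t\int\rho_1^s\,d\mu$ for all $s\ge1+1/\beta$.
Letting $s\to\infty$, we get
\begin{equation}\label{eq:density}
\|\rho_t\|_\infty\le\max\{\|\rho_0\|_\infty,\|\rho_1\|_\infty\}.
\end{equation}

\section{Gradient estimate for the Poisson semigroup}\label{sec:grad}

On $M\times(0,\infty)$, we write $\cL:=L+\partial_y^2$ and $\bn:=(\nabla,\partial_y)$.

\begin{proof}[Proof of Theorem \ref{thm:grad}]
The function $U(x,y):=P_yf(x)$ is smooth and $\cL U=0$.
Put $\zeta:=(\nabla U,\sqrt b\,U_y)$ and
\[
\Theta^2:=\|\nabla^2U\|^2+(1+b)|\nabla U_y|^2+bU_{yy}^2.
\]
The covariant derivative of $\zeta$ has operator norm at most $\Theta$, and $|\bn U|^2\le|\zeta|^2\le b|\bn U|^2$.
By \eqref{eq:bochner} and $LU=-U_{yy}$,
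\[
\tfrac12\cL|\zeta|^2=\Gamma_2(U)+(1+b)|\nabla U_y|^2+bU_{yy}^2\ge\Theta^2/b.
\]
For $\ep>0$, let $\Psi:=(y^2|\zeta|^2+16b^2U^2+\ep)^{1/2}$.
Then
\begin{align*}
\tfrac12\cL\Psi^2&\ge\frac{y^2\Theta^2}{b}-4y|\zeta|\Theta+|\zeta|^2+16b^2|\bn U|^2\\
&\ge\frac{y^2\Theta^2}{2b}+|\zeta|^2+8b^2|\bn U|^2.
\end{align*}
Hence $|\bn\Psi|^2\le(y\Theta+|\zeta|)^2+16b^2|\bn U|^2\le2b\,\cL\Psi^2$, and
\[
\cL\Psi^p=\frac p2\Psi^{p-2}\bigl(\cL\Psi^2-2(2-p)|\bn\Psi|^2\bigr)\ge0.
\]

Let $w$ be the positive part of $\Psi^p-P_y[(16b^2f^2+\ep)^{p/2}]$.
It satisfies $\cL w\ge0$ weakly.
By \eqref{eq:hess} and the spectral theorem, $\Psi$ and $\nabla\Psi$ lie in $L^2(\mu)$, locally uniformly in $y$.
So $w$ and $\nabla w$ lie in $L^1(\mu)$, locally uniformly in $y$.
Testing with cut-off functions on $M$ whose gradients tend uniformly to $0$, we see that $y\mapsto\int w\,d\mu$ is convex.
This function is bounded, because $y\|\nabla U\|_2=y\|U_y\|_2\le\|f\|_2$, and so it is nonincreasing.
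It tends to $0$ as $y\to0$, because $y\zeta\to0$ and $U\to f$ in $L^2(\mu)$.
Therefore $w=0$, and we let $\ep\to0$.
\end{proof}

Until the end of Section \ref{sec:rect}, $\{M_n\}$ is a $(\beta,k)$-admissible sequence, and $C$ denotes constants depending only on $\beta$ and $k$.
Choose measurably an orthonormal eigenbasis of $\Ric_{-\beta}$.
Let $\nabla^\perp u$ be the component of $\nabla u$ orthogonal to the first $k$ eigenvectors; it is zero if $\dim M_n\le k$.
By \eqref{eq:hess} and (A3),
\begin{equation}\label{eq:perp}
\sup_n\|Lu_n\|_2<\infty\quad\Longrightarrow\quad|\nabla^\perp u_n|\to0\text{ in measure}.
\end{equation}

By a {\it partition} we mean a Borel partition $\{E_a\}$ of each $M_n$, indexed by a finite set independent of $n$.
We put
\[
h_a(x,y):=P_y\1_{E_a}(x),\qquad\psi_a:=y|\bn h_a|/h_a.
\]
Null cells are ignored, so that $h_a>0$ and $\sum_ah_a=1$.
Let $p':=p/(p-1)>2$, and fix $q$ with $2<2q<p'$.
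The point of the next lemma is that $C$ does not depend on the number of cells.

\begin{lem}\label{lem:fisher}
For every partition, $\sum_ah_a\psi_a^{2q}\le C+e_n(x,y)$, where the functions $e_n\ge0$ are uniformly bounded and $\int e_n(\cdot,y)\,d\mu_n\to0$ for each $y>0$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:grad} to all linear combinations of the $\1_{E_a}$.
By duality, for every unit vector $v$ at $(x,y)$,
\begin{equation}\label{eq:dual}
\sum_ah_a\,|y\,\partial_vh_a/h_a|^{p'}\le(4b)^{p'}.
\end{equation}
Put $\psi_a^\perp:=y|\nabla^\perp h_a|/h_a$.
Using \eqref{eq:dual} for $\partial_y$ and the first $k$ eigenvectors, together with Minkowski's inequality, we get
\[
\sum_ah_a\psi_a^{2q}\le C+C\sum_ah_a(\psi_a^\perp)^{2q}.
\]
Write $2q=\theta+(1-\theta)p'$ with $0<\theta<1$.
Since \eqref{eq:dual} also gives $h_a(\psi_a^\perp)^{p'}\le C$ for each $a$, we have $h_a(\psi_a^\perp)^{2q}\le C(y|\nabla^\perp h_a|)^\theta$.
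This is bounded by Theorem \ref{thm:grad}, and it tends to $0$ in measure by \eqref{eq:perp}, since $\|Lh_a(\cdot,y)\|_2\le y^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:cpt}}\label{sec:cpt}

Let $X_t$ be the stationary diffusion on $M_n$, and let $H_t$ be an independent Brownian motion with generator $\partial_y^2$ started at $y_0>0$.
Denote their joint filtration by $\cF_t$.
Put $y_j:=2^{-j}y_0$, and let $\tau_j$ and $\tau_\infty$ be the hitting times of $y_j$ and $0$ by $H$.
The points
\[
W_j:=X_{\tau_j},\qquad Z:=X_{\tau_\infty}
\]
all have law $\mu_n$.
Given a partition, let $\xi$ be the index with $Z\in E_\xi$.
By subordination, $\bP(\xi=a\mid\cF_t)=h_a(X_t,H_t)$ for $t<\tau_\infty$.
We define the {\it information at level $j$} by
\[
I_j:=\log\frac{h_\xi(W_j,y_j)}{\mu_n(E_\xi)}.
\]
For nonnegative $\cF_{\tau_j}$-measurable variables $g_a$ and $\Lambda\in\R$, conditioning gives
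\begin{equation}\label{eq:decouple}
\E[g_\xi\1_{\{I_j\le\Lambda\}}]\le e^\Lambda\sum_a\mu_n(E_a)\,\E g_a.
\end{equation}

\begin{lem}\label{lem:incr}
Put $s:=(1+q)/2>1$.
For every partition and $0\le i<j$,
\[
\limsup_{n\to\infty}\|(I_j-I_i)_+\|_{L^s(\bP)}\le C(j-i).
\]
\end{lem}

\begin{proof}
With $\psi_a$ evaluated at $(X_t,H_t)$, put
\[
\sigma:=\int_{\tau_i}^{\tau_j}\frac{dt}{H_t^2},\qquad
Q_a:=\int_{\tau_i}^{\tau_j}\psi_a^2\,\frac{dt}{H_t^2},\qquad
Q':=\int_{\tau_i}^{\tau_j}\psi_\xi^{2q}\,\frac{dt}{H_t^2}.
\]
By It\^o's formula, $\rho_a:=h_a(W_j,y_j)/h_a(W_i,y_i)$ equals $e^{N_a-Q_a}$, where $N_a$ is the increment of a continuous local martingale and has quadratic variation $2Q_a$.
Hence $\E[\rho_a^2e^{-2Q_a}\mid\cF_{\tau_i}]\le1$, and
\[
\E e^{I_j-I_i-2Q_\xi}=\E\sum_ah_a(W_i,y_i)\rho_a^2e^{-2Q_a}\le1.
\]
Thus $\|(I_j-I_i)_+\|_s\le2+2\|Q_\xi\|_s$.

In the clock $\int dt/H_t^2$, the process $\log H$ is a Brownian motion with drift $-1$.
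So $\sigma$ is a sum of $j-i$ copies of a fixed random variable with finite moments of all orders.
By Lemma \ref{lem:fisher}, the independence of $X$ and $H$, and dominated convergence,
\[
\limsup_{n\to\infty}\E Q'=\limsup_{n\to\infty}\E\int_{\tau_i}^{\tau_j}\sum_ah_a\psi_a^{2q}\,\frac{dt}{H_t^2}\le C\,\E\sigma.
\]
Since $Q_\xi\le\sigma^{1-1/q}(Q')^{1/q}$ and $s<q$, H\"older's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:base}
For every $\ep>0$, there is a power of two $y_0=y_0(\ep)$, depending only on $\ep,\beta,k$ and the bounds in {\rm (A2)}, such that $\limsup_n\bP(I_0>1)\le\ep$ for every partition.
\end{lem}

\begin{proof}
If $|f|\le1$, then $P_rf$ is $(4b/r)$-Lipschitz.
By (A2) and \eqref{eq:approx},
\[
\Var_{\mu_n}(f)\le2r^2\|\nabla f\|_2^2+\omega(r),
\]
where $\omega$ is independent of $n$ and $f$, and $\omega(r)\to0$ as $r\to\infty$.
Consider the unit vector $v(x):=(\sqrt{h_a(x,y_0)})_a$.
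Lemma \ref{lem:fisher} gives $\int|\nabla v|^2d\mu_n\le Cy_0^{-2}+o(1)$.
We apply the variance bound to $\cos\langle G,v\rangle$ and $\sin\langle G,v\rangle$, add the results, and average over a standard Gaussian vector $G$.
This yields
\[
\iint\bigl(1-e^{-|v(x)-v(x')|^2/2}\bigr)\,d\mu_n^{\otimes2}\le Cr^2y_0^{-2}+2\omega(r)+o(1).
\]
The integrand is at least $|v(x)-v(x')|^2/4$.
On the other hand,
\[
\bP(I_0>1)\le2\sum_a\int|h_a(\cdot,y_0)-\mu_n(E_a)|\,d\mu_n\le4\iint|v(x)-v(x')|\,d\mu_n^{\otimes2}.
\]
We choose first $r$ and then $y_0$ large.
\end{proof}

Next we consider $1$-Lipschitz maps $\Phi_n\colon M_n\to(\R^d,\|\cdot\|_\infty)$ with $d$ fixed.
After a translation, the measures $\nu_n:=(\Phi_n)_\#\mu_n$ are tight by (A2).
Given $\eta>0$, divide $\R^d$ into finitely many Borel sets of diameter at most $\eta$ and one exceptional set whose $\nu_n$-measure is at most $\eta$ for all $n$.
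Pick a point $z_a$ in each set.
We call the pull-back by $\Phi_n$ an {\it $\eta$-partition}.

\begin{lem}\label{lem:disp}
Let $y_0=y_0(\ep)$ and $1\le i\le J$.
The upper limit, as $n\to\infty$, of the probability that
\[
\|\Phi_n(Z)-\Phi_n(W_j)\|_\infty>Cj^5y_j\quad\text{for some }j\in[i,J]
\]
is at most $\ep+C/i$.
\end{lem}

\begin{proof}
Take an $\eta$-partition with $\eta<y_J$.
Put $f_a:=\|\Phi_n-z_a\|_\infty$ and $\Delta_l:=\tau_{l+1}-\tau_l$.
Each of the three events
\begin{gather*}
\{I_{l+1}-I_0>l^4\},\qquad\{\Delta_l>l^6y_l^2\},\\
\{I_{l+1}\le1+l^4\text{ and }|f_\xi(W_l)-f_\xi(W_{l+1})|>3l^2\sqrt{\Delta_l}\}
\end{gather*}
has probability at most $Cl^{-3}+o(1)$.
For the first, use Lemma \ref{lem:incr}.
For the second, use the law of the Brownian hitting time.
For the third, \eqref{eq:decouple} and \eqref{eq:gauss}, applied conditionally on $H$, give the bound $2\exp(1+l^4-\frac94l^4)$.

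By \eqref{eq:gauss} for the $d$ coordinates, there is $J'>J$, independent of $n$, such that $\|\Phi_n(W_{J'})-\Phi_n(Z)\|_\infty\le\eta$ with probability at least $1-\eta$.
Also $f_\xi(Z)\le\eta$ with probability at least $1-\eta$.
Suppose that both inequalities hold, that $I_0\le1$, and that none of the three events occurs for $i\le l<J'$.
Then, for $i\le j\le J$,
\[
\|\Phi_n(Z)-\Phi_n(W_j)\|_\infty\le f_\xi(Z)+f_\xi(W_j)\le3\eta+3\sum_{l\ge j}l^5y_l\le Cj^5y_j.
\]
The excluded probability is at most $\ep+C/i+2\eta+o(1)$, and $\eta$ is arbitrary.
\end{proof}

\begin{prop}\label{prop:cover}
For every $\ep>0$, there is $\theta>0$, depending only on $\ep,\beta,k$ and the bounds in {\rm (A2)}, such that for any $d$ and $\{\Phi_n\}$ as above,
\[
\nu_n(\{z\mid\nu_n(B_\ep(z))\le\theta\})<\ep\quad\text{for all large }n.
\]
\end{prop}

\begin{proof}
Take $y_0=y_0(\ep/8)$ and an $(\ep/8)$-partition.
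By Lemmas \ref{lem:incr}--\ref{lem:disp}, there are $j$ and $\Lambda$, independent of $d$ and $\{\Phi_n\}$, such that with probability at least $1-\frac58\ep-o(1)$ the cell $\xi$ is not exceptional, $I_j\le\Lambda$, and $\|\Phi_n(Z)-\Phi_n(W_j)\|_\infty\le\ep/3$.
If in addition $\nu_n(B_\ep(\Phi_n(Z)))\le\theta$, then $\Phi_n(W_j)$ lies in $B_{\ep/2}(z_\xi)$, and this ball has measure at most $\theta$.
By \eqref{eq:decouple}, all of this happens with probability at most $e^\Lambda\theta$.
We take $\theta:=e^{-\Lambda}\ep/8$.
\end{proof}

Consider a maximal disjoint family of $\ep$-balls of $\nu_n$-measure greater than $\theta$ centered in the support.
It has at most $1/\theta$ members, and the centers are within $\OD(M_n;-\theta)+2\ep$ of each other.
Hence there is $D=D(\ep)$, independent of $d$ and $\{\Phi_n\}$, such that for large $n$:
\begin{itemize}
\item[$(*)_\ep$] there is a set of at most $D$ points and of diameter at most $D$ whose closed $2\ep$-neighborhood has $\nu_n$-measure greater than $1-\ep$.
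\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:cpt}]
Fix $\ep>0$ and an integer $d>(2D/\ep+1)^D$.
Suppose that, for infinitely many $n$, there are $d$ functions in $\Lip_1(M_n)$ whose mutual Ky Fan distances modulo constants exceed $5\ep$.
Along this subsequence, use them as the coordinates of $\Phi_n$, and translate so that one of the points in $(*)_\ep$ is the origin.
By the pigeonhole principle, two coordinates differ by at most $\ep$ at all these points.
The corresponding functions then differ by at most $5\ep$ on a set of measure greater than $1-\ep$, which is a contradiction.

Thus, for large $n$, there is a $1$-Lipschitz map $\Phi_n^\ep\colon M_n\to\R^d$ whose coordinates form a $5\ep$-net of $\Lip_1(M_n)$ modulo constants.
Let $M_n^\ep$ be the space $(\R^d,\|\cdot\|_\infty)$ with the push-forward measure.
By Lemma \ref{lem:facts}(2), $\conc(M_n,M_n^\ep)\le5\ep$.
Choose $l(n)\to\infty$ so slowly that $M_n^{1/l(n)}$ is defined and satisfies $(*)_{1/l}$ for all $l\le l(n)$.
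By Lemma \ref{lem:facts}(1), a subsequence of $\{M_n^{1/l(n)}\}$ box-converges to an mm-space.
The same subsequence of $\{M_n\}$ concentrates to it.
\end{proof}

\section{Measure of small balls in the limit space}\label{sec:ball}

We now assume that $\{M_n\}$ concentrates to $(Y,d_Y,m)$, and we fix maps $p_n$ satisfying \eqref{eq:enforce}--\eqref{eq:exact}.

\begin{prop}\label{prop:doubling}
For $m$-almost every $z\in Y$,
\[
\lim_{j\to\infty}\frac1j\log\frac{m(B_{2^{-j}}(z))}{m(B_{2^{-j-1}}(z))}=0.
\]
\end{prop}

\begin{proof}
Fix $\ep,\alpha>0$ and let $y_0=y_0(\ep)$.
For large $i$ and any $J\ge i$,
\begin{equation}\label{eq:dispY}
\limsup_{n\to\infty}\bP\bigl(d_Y(p_nZ,p_nW_j)>j^6y_j\text{ for some }j\in[i,J]\bigr)\le\ep+\frac Ci.
\end{equation}
To see this, take finitely many points whose $\eta$-balls cover all but $\eta$ of the mass of $Y$.
Approximate their distance functions by \eqref{eq:enforce}, apply Lemma \ref{lem:disp}, and let $\eta\to0$.

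Fix a large $j$ and put
\[
r:=y_j,\qquad j^-:=j-\lceil2\log_2j\rceil,\qquad j^+:=j+\lceil7\log_2j\rceil.
\]
Then $r/y_{j^-}\le j^{-2}$ and $(j^+)^6y_{j^+}\le r/8$.
Divide $Y$ into finitely many Borel sets $Y_a$ of diameter at most $r/8$ and one exceptional set of measure at most $j^{-2}$.
We use the pull-back of this partition by $p_n$.
For the nonexceptional cells, choose $z_a\in Y_a$ and put $B_a:=B_{r/4}(z_a)$ and $B_a':=B_{2r}(z_a)$.
We estimate three events, always intersected with the event that $\xi$ is not exceptional.

(i) {\it $p_nW_{j^+}\in B_\xi$ and $e^{I_{j^+}}m(B_\xi)\le j^{-2}$.}
The probability is at most
\[
\sum_a\int_{p_n^{-1}(B_a)}\frac{\mu_n(E_a)}{j^2m(B_a)}\,d\mu_n\le j^{-2}.
\]

(ii) {\it $e^{I_{j^-}}m(B'_\xi)>j^2$.}
Put $y:=y_{j^-}$ and
\[
T_a:=\{x\mid h_a(x,y)\,m(B_a')>j^2\mu_n(E_a)\}.
\]
Markov's inequality gives $\mu_n(T_a)\le j^{-2}m(B_a')$.
So the mean of $P_y\1_{T_a}$ over $p_n^{-1}(B_a')$ is at most $j^{-2}$.
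This function is $(4b/y)$-Lipschitz with values in $[0,1]$.
By \eqref{eq:enforce}, its mean over $E_a$ is at most $j^{-2}+16br/y+o(1)$.
By the symmetry of $P_y$, the probability of (ii) is
\[
\sum_a\int_{T_a}h_a(\cdot,y)\,d\mu_n=\sum_a\int_{E_a}P_y\1_{T_a}\,d\mu_n\le Cj^{-2}+o(1).
\]

(iii) {\it $I_{j^+}-I_{j^-}>\alpha j$.}
By Lemma \ref{lem:incr}, the probability is at most $(C\log j/(\alpha j))^s+o(1)$.

Put $z:=p_nZ$.
If $\xi$ is not exceptional, $d_Y(z,p_nW_{j^+})\le r/8$, and none of (i)--(iii) occurs, then
\begin{equation}\label{eq:ratio}
\frac{m(B_r(z))}{m(B_{r/2}(z))}\le\frac{m(B'_\xi)}{m(B_\xi)}\le j^4e^{I_{j^+}-I_{j^-}}\le j^4e^{\alpha j}.
\end{equation}
The law of $z$ is $m$ for every $n$.
We combine these estimates for finitely many $j\ge i$ with \eqref{eq:dispY}, let $n\to\infty$, and then let the range of $j$ increase.
The set of $z$ for which the left side of \eqref{eq:ratio} exceeds $j^4e^{\alpha j}$ for some $j\ge i$ has measure at most
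\[
\ep+\frac Ci+\sum_{j\ge i}\Bigl(\frac C{j^2}+\Bigl(\frac{C\log j}{\alpha j}\Bigr)^s\Bigr).
\]
Since $s>1$, this tends to $\ep$ as $i\to\infty$.
As $y_0$ is a power of two, the upper limit in the proposition is at most $\alpha$ outside a set of measure $\ep$.
Both $\ep$ and $\alpha$ are arbitrary.
\end{proof}

\begin{cor}\label{cor:gain}
Let $A\subset Y$ be a Borel set and let $0\le w\in L^1(m)$.
For almost every $x\in A$ and every $\delta>0$, we have $m(A\cap B_{\delta r}(x))>0$ for all $r>0$, and
\[
\lim_{r\to0}\frac{r}{m(A\cap B_{\delta r}(x))}\int_{B_{4r}(x)}w\,dm=0.
\]
\end{cor}

\begin{proof}
Let $r=2^{-j}$.
Since $B_r(z)\subset B_{2r}(x)$ for $z\in B_r(x)$, Fubini's theorem gives
\[
\int_Y\frac1{m(B_{2r}(x))}\int_{B_r(x)}w\,dm\,dm(x)\le\|w\|_1.
\]
Next, the set of $x\in A$ with $m(A\cap B_r(x))<j^{-2}m(B_{r/2}(x))$ has measure at most $j^{-2}$.
Indeed, it is covered by balls $B_r(x_i)$ centered in it such that the $B_{r/2}(x_i)$ are disjoint.
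By the Borel--Cantelli lemma, for almost every $x\in A$ and all large $j$,
\[
\int_{B_r(x)}w\,dm\le j^2m(B_{2r}(x)),\qquad m(A\cap B_r(x))\ge j^{-2}m(B_{r/2}(x)).
\]
By Proposition \ref{prop:doubling}, the expression in the corollary is at most $r^{1-o(1)}$.
\end{proof}

\section{Proof of Theorem \ref{thm:rect}}\label{sec:rect}

We begin with the geodesics along which Hessians will be integrated.

\begin{lem}\label{lem:geod}
Let $S,S'\subset Y$ be compact sets of positive measure.
Put $D:=2/\min\{m(S),m(S')\}$ and let $R>\max_{S\times S'}d_Y$.
For large $n$, there is a random minimal geodesic $\gamma\colon[0,1]\to M_n$, of length $\ell\le R$, such that
\begin{enumerate}
\item $p_n\gamma_0\in S$ and $p_n\gamma_1\in S'$,
\item the law of $\gamma_t$ is at most $D\mu_n$ for every $t$,
\item $d_Y(p_n\gamma_0,p_n\gamma_t)-t\ell\to0$ in probability for every $t$.
\end{enumerate}
\end{lem}

\begin{proof}
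Let $\pi$ be a $W_2$-optimal coupling of the normalized restrictions of $m$ to $S$ and $S'$, with cost $W^2$.
Split $S$ and $S'$ into finitely many Borel sets $S_i$ and $S_j'$ of diameter at most $\eta$, ignoring null ones.
Put $s_{ij}:=\sup_{S_i\times S_j'}d_Y$.
Let $\lambda_i$ and $\lambda_j'$ be the normalized restrictions of $\mu_n$ to $p_n^{-1}(S_i)$ and $p_n^{-1}(S_j')$.

Suppose that $\lambda_i(U)>\eta$.
By \eqref{eq:enforce}, the function $d_{M_n}(U,\cdot)$ is $o(1)$-close to $f\circ p_n$ for some $f\in\Lip_1(Y)$, uniformly in $U$.
Then $f\le o(1)$ somewhere on $S_i$, so $f\le s_{ij}+o(1)$ on $S_j'$.
Hence the $(s_{ij}+\eta)$-neighborhood of $U$ has $\lambda_j'$-measure $1-o(1)$.
By Strassen's theorem, for large $n$, $\lambda_i$ and $\lambda_j'$ can be coupled at distance at most $s_{ij}+\eta$ outside mass $\eta$.

We mix these couplings with the weights $\pi(S_i\times S'_j)$, discard the bad part, restrict to a compact set of nearly full mass, normalize, and let $\eta\to0$ slowly.
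The resulting marginals have densities at most $(\frac12+o(1))D$ and are at $W_2$-distance at most $W+o(1)$.
Let $\gamma$ be their optimal geodesic plan.
By \eqref{eq:density}, the same density bound holds at all times.

Put $\ell':=d_Y(p_n\gamma_0,p_n\gamma_1)\le\max_{S\times S'}d_Y$.
The laws of $p_n\gamma_0$ and $p_n\gamma_1$ converge in total variation to the marginals of $\pi$, so
\[
\E\ell'^2\ge W^2-o(1)\ge\E\ell^2-o(1).
\]
By \eqref{eq:almostlip}, $d_Y(p_n\gamma_t,p_n\gamma_{t'})\le|t-t'|\ell+o(1)$ with probability tending to $1$.
Hence $\E(\ell'^2-\ell^2)_+\to0$, and so $\ell-\ell'\to0$ in probability.
The triangle inequality now gives (3).
Finally, we condition on $\ell\le R$, an event of probability tending to $1$.
\end{proof}

Fix a nonprincipal ultrafilter on the positive integers.
In the rest of the proof of Theorem \ref{thm:rect}, limits in $n$ are taken along it.
We write $g_n\rightsquigarrow g$ if $g_n-g\circ p_n\to0$ in measure.
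By \eqref{eq:exact}, this convergence commutes with continuous operations and satisfies Fatou's lemma.
It implies $\|g_n-g\circ p_n\|_1\to0$ if $\|g_n\|_2$ is bounded.

\begin{lem}\label{lem:rellich}
If $\|g_n\|_2+\|\nabla g_n\|_2$ is bounded, then $g_n\rightsquigarrow g$ for some $g\in L^2(m)$.
\end{lem}

\begin{proof}
For uniformly bounded and uniformly Lipschitz sequences, this follows from \eqref{eq:enforce} and the Arzel\`a--Ascoli theorem, and the limit is Lipschitz.
In general, truncate $g_n$ and apply $P_y$.
By Theorem \ref{thm:grad} and \eqref{eq:approx}, this approximates $\{g_n\}$ by such sequences, in measure and uniformly in $n$.
The completeness of the Ky Fan metric gives the lemma.
\end{proof}

Let $\cD$ be the space of sequences $u=\{u_n\}$ of smooth functions in the domain of $L$ for which $\|u_n\|_\infty$, $\|\nabla u_n\|_\infty$, and $\|Lu_n\|_2$ are bounded.
For $u,v\in\cD$, Lemma \ref{lem:rellich} and \eqref{eq:hess} give limits
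\[
u_n\rightsquigarrow\bar u,\qquad\langle\nabla u_n,\nabla v_n\rangle\rightsquigarrow\Gamma(u,v),
\]
and $\bar u$ is Lipschitz.

\begin{lem}\label{lem:smooth}
For every bounded $f\in\Lip_1(Y)$ and $\eta>0$, there is $u\in\cD$ with
\[
\|\bar u-f\|_1\le\eta,\qquad\bigl\|\bigl(\Gamma(u,u)^{1/2}-1\bigr)_+\bigr\|_1\le\eta.
\]
\end{lem}

\begin{proof}
Take uniformly bounded $f_n\in\Lip_1(M_n)$ with $f_n\rightsquigarrow f$, and put $v_n^t:=e^{tL}f_n$.
Then $\|\nabla v_n^t\|_2\le1$ and $\|Lv_n^t\|_2\le t^{-1/2}$.
By \eqref{eq:hess} and Lemma \ref{lem:rellich}, $|\nabla v_n^t|\rightsquigarrow g_t$ for some $g_t$.
The function $e(t):=\lim_n\|\nabla v_n^t\|_2^2$ is bounded and monotone, and
\[
\|g_t-g_{t'}\|_2^2\le\lim_n\|\nabla v_n^t-\nabla v_n^{t'}\|_2^2=e(t)+e(t')-2e\Bigl(\frac{t+t'}2\Bigr).
\]
So $g_t$ converges in $L^2(m)$ to some $g_0$ as $t\to0$.

Let $\chi\in\Lip_1(Y)$ be bounded and nonnegative, and take $\chi_n\rightsquigarrow\chi$ with the same bounds.
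Integration by parts gives
\[
\frac d{dt}\int\chi_n|\nabla v_n^t|^2d\mu_n\le-2\int Lv_n^t\,\langle\nabla\chi_n,\nabla v_n^t\rangle\,d\mu_n\le\frac2{\sqrt t}.
\]
Hence $\int\chi g_t^2\,dm\le\int\chi\,dm+4\sqrt t$.
Since $\chi$ is arbitrary, $g_0\le1$ almost everywhere.

The sequence $u_n:=P_tv_n^t$ belongs to $\cD$ by Theorem \ref{thm:grad}.
The spectral theorem gives $\|u_n-f_n\|_2\le t+\sqrt t$ and $\|\nabla(u_n-v_n^t)\|_2\le t\|Lv_n^t\|_2\le\sqrt t$.
It remains to take $t$ small.
\end{proof}

For $F=(u^1,\dots,u^l)\in\cD^l$, let $\Gamma(F)$ be the matrix $(\Gamma(u^i,u^j))$.
We allow $l=0$, with $\det\Gamma(F)=1$.
We call $(A,F)$ a {\it chart} if $A\subset Y$ is compact, $m(A)>0$, and
\begin{itemize}
\item $\Gamma(F)\ge c^2\,\mathrm{Id}$ almost everywhere on $A$ for some $c>0$,
\item $\det\Gamma((F,v))=0$ almost everywhere on $A$ for every $v\in\cD$.
\end{itemize}
By \eqref{eq:perp}, $\det\Gamma(F)=0$ almost everywhere if $l>k$.
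Given a set of positive measure, we may therefore choose $F$ with $l$ maximal such that $\det\Gamma(F)>0$ on a subset of positive measure.
This produces a chart inside the given set.
By exhaustion, countably many charts, each with $l\le k$, cover almost all of $Y$.

Fix a chart $(A,F)$ and put $w_n:=\sum_i\|\nabla^2u_n^i\|$.
These functions are bounded in $L^2$ by \eqref{eq:hess}.
Let $w\in L^2(m)$ be the weak limit of their conditional expectations given $p_n$.

\begin{prop}\label{prop:chart}
Let $x,x'\in A$, $r:=d_Y(x,x')>0$, and $0<\delta<1/4$.
Suppose that $S:=A\cap B_{\delta r}(x)$ and $S':=A\cap B_{\delta r}(x')$ have positive measure.
Then
\[
\frac{cr}4\le|\bar F(x)-\bar F(x')|+2\delta r\Lip(\bar F)+\frac{8r^2}{\min\{m(S),m(S')\}}\int_{B_{3r}(x)}w\,dm.
\]
\end{prop}

\begin{proof}
Denote the right side by $\Xi$, and take $\gamma$ from Lemma \ref{lem:geod} with $R=2r$.
Note that $\lim_n\E\ell\ge r/2$.
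Since $\gamma$ is a geodesic,
\[
\sup_t|dF_n(\dot\gamma_t)|\le|F_n(\gamma_1)-F_n(\gamma_0)|+4r^2\int_0^1w_n(\gamma_t)\,dt.
\]
Moreover,
\[
\E w_n(\gamma_t)\le D\int_{p_n^{-1}(B_{3r}(x))}w_n\,d\mu_n+\sqrt D\,\|w_n\|_2\,\bP(p_n\gamma_t\notin B_{3r}(x))^{1/2}.
\]
The last probability tends to $0$ in the ordinary sense, so dominated convergence applies to its integral in $t$.
We obtain
\begin{equation}\label{eq:upper}
\lim_n\E\sup_t|dF_n(\dot\gamma_t)|\le\Xi.
\end{equation}

We now bound the speed from below near time $0$, where $p_n\gamma$ is still likely to be in $A$.
Fix $t\in(0,1)$ and $\eta>0$.
Let $z_1,\dots,z_T$ be an $\eta$-net of $S$, and put $f_a:=\min\{d_Y(z_a,\cdot),3r\}$.
For $z\in S$ and $z'\in Y$,
\[
\min\{d_Y(z,z'),3r\}\le\max_a|f_a(z')-f_a(z)|+2\eta.
\]
Approximate $f_a$ by $v^a\in\cD$ as in Lemma \ref{lem:smooth}, with error $\eta/T$.
Lemma \ref{lem:geod} then gives
\begin{equation}\label{eq:lower}
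\frac{tr}2\le\lim_n\E\int_0^t\max_a|dv_n^a(\dot\gamma_\tau)|\,d\tau+(2+2D)\eta.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the span of the $\nabla u_n^i$.
On $p_n^{-1}(A)$, outside a set of measure tending to $0$, the Gram matrix of these vectors is at least $(c^2/4)\mathrm{Id}$.
There $|\Pi e|\le\frac2c|dF_n(e)|$ for every tangent vector $e$, and hence
\[
|dv_n^a(e)|\le\frac2c|dF_n(e)|+\bigl((|\nabla v_n^a|-1)_++|(1-\Pi)\nabla v_n^a|\bigr)|e|.
\]
The quantity $|(1-\Pi)\nabla v_n^a|^2$ is a quotient of Gram determinants, so it tends to $0$ in measure on $p_n^{-1}(A)$ by the definition of a chart.
All the gradients are uniformly bounded.
Therefore, on the whole of $M_n$,
\[
\max_a|dv_n^a(e)|\le\frac2c|dF_n(e)|+(\1_{Y\setminus A}\circ p_n+\rho_n)|e|,\qquad\lim_n\|\rho_n\|_1\le\eta.
\]

Let $A^t$ be the $3rt$-neighborhood of $A$.
For $\tau\le t$, Lemma \ref{lem:geod} gives $\bP(p_n\gamma_\tau\notin A)\le D\,m(A^t\setminus A)+o(1)$, again in the ordinary sense.
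Inserting these bounds and \eqref{eq:upper} into \eqref{eq:lower} and letting $\eta\to0$, we get
\[
\frac{tr}2\le\frac{2t}c\,\Xi+2rtD\,m(A^t\setminus A).
\]
Divide by $t$ and let $t\to0$.
Since $A$ is closed, $m(A^t\setminus A)\to0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
It suffices to treat one chart $(A,F)$.
Fix $\delta<1/4$ with $2\delta\Lip(\bar F)\le c/16$.
By Corollary \ref{cor:gain}, there is a measurable function $r_0$, positive almost everywhere on $A$, such that
\[
\frac{8r}{m(A\cap B_{\delta r}(x))}\int_{B_{4r}(x)}w\,dm\le\frac c{16}\qquad\text{for }0<r<r_0(x).
\]
If $r=d_Y(x,x')$, then $B_{3r}(x)\subset B_{4r}(x)\cap B_{4r}(x')$.
So Proposition \ref{prop:chart} yields
\[
|\bar F(x)-\bar F(x')|\ge\frac c8\,d_Y(x,x')\quad\text{if }d_Y(x,x')<\min\{r_0(x),r_0(x')\}.
\]
Up to a null set, $A$ is a countable union of compact sets on each of which $r_0$ exceeds the diameter.
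On each of them $\bar F$ is bi-Lipschitz.

For the absolute continuity, let $l\ge1$, and let $G_n$ be the Gram matrix of the $\nabla u_n^i$.
Take a smooth function $\chi\ge0$, compactly supported in the positive definite matrices, with $\chi(\Gamma(F))=1$ almost everywhere on $A$.
The vector fields $\zeta_i:=\chi(G_n)\sum_j(G_n^{-1})_{ij}\nabla u_n^j$ are bounded, and their weighted divergences are bounded in $L^2$ by \eqref{eq:hess}.
For $\varphi\in C_c^\infty(\R^l)$,
\[
\int\chi(G_n)\,(\partial_i\varphi)(F_n)\,d\mu_n=-\int\varphi(F_n)\operatorname{div}_{\mu_n}\zeta_i\,d\mu_n.
\]
Thus $\nu:=\bar F_\#(\chi(\Gamma(F))\,m)$ satisfies $|\int\partial_i\varphi\,d\nu|\le\mathrm{const}\cdot\|\varphi\|_\infty$ for all $i$.
A finite measure with this property is absolutely continuous, by Malliavin's lemma \cite[Lemma 2.1.1]{Nualart}.
Since $\bar F_\#(m|_A)\le\nu$, the theorem follows.
\end{proof}

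\begin{proof}[Proof of Corollary \ref{cor:box}]
Let $(M,\mu)$ be any member of the sequence.
The constant sequence $M,M,\dots$ is $(\beta,k)$-admissible with the same bounds in (A2).
Apply Proposition \ref{prop:cover} to it, with the distance functions from the first $d$ points of a dense sequence as coordinates, and let $d\to\infty$.
We get $\mu(\{x\mid\mu(B_\ep(x))<\theta\})\le\ep$, with $\theta$ independent of $M$.
As in the derivation of $(*)_\ep$, this verifies the criterion of Lemma \ref{lem:facts}(1).
Theorem \ref{thm:rect} applies to the limit.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{ex}[Convex measures]
Let $M$ be an $n$-dimensional manifold with $\mu=v^{-(n+\beta)}\vol_g$.
Then
\[
\Ric_{-\beta}=\Ric_g+(n+\beta)\frac{\nabla^2v}{v}.
\]
So (A1) holds if $\Ric_g\ge0$ and $v$ is convex.
In that case (A3) holds as soon as the $(k+1)$-th eigenvalue of $n\nabla^2v/v$ diverges in measure.
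No symmetry is needed.

For the scaled Cauchy space, $v$ is a multiple of $(1+n\|x\|^2)^{1/2}$ on $\R^n$, and $r_2=n(n+\beta)/(1+n\|x\|^2)$.
The laws of $\|x\|$ are tight \cite[Section 5]{EKM}, so (A2) and (A3) hold with $k=1$.
Our theorems thus give the existence of subsequential limits and the bound one on their dimension; the explicit limit measure is found in \cite{EKM}.
By \cite[Theorem 1.8]{EKM}, this example also shows that concentration in Theorem \ref{thm:cpt} cannot be improved to box-convergence.
\end{ex}

\begin{ex}[Sharpness of the dimension]
The products of the $k$-dimensional standard Gaussian space with the unit spheres $S^n$ are $(\beta,k)$-admissible and concentrate to the Gaussian factor.
The $n$-dimensional standard Gaussian spaces satisfy (A1) and (A2) but have no concentrating subsequence \cite{MMG}.
Hence (A3) cannot be omitted.
\end{ex}

\begin{ex}[Sharpness of the lower bound]
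Take covers of a fixed closed hyperbolic surface whose degrees tend to infinity and whose spectral gaps are bounded below, for instance congruence covers of an arithmetic surface.
With normalized area, they satisfy (A2) by \cite{GM}, and (A3) with $k=2$.
A fixed proportion of the area lies in disjoint discs of a fixed radius, and the number of these discs diverges.
Sums of bump functions on the discs, with arbitrary signs, give arbitrarily many $1$-Lipschitz functions that are uniformly separated in measure modulo constants.
This is incompatible with \eqref{eq:enforce}, so no subsequence concentrates.
After rescaling, we see that $0$ in (A1) cannot be replaced by any negative number.
\end{ex}

\end{document}
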